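\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Mainf}[Thm]{First Main Theorem}
\newtheorem{Mains}[Thm]{Second Main Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\Qp}{\B{Q}_p}
\newcommand{\Qb}{\overline{\B{Q}}_p}
\newcommand{\Ql}{\overline{\B{Q}}_\ell}
\newcommand{\Gm}{\Gamma}
\newcommand{\Dt}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\an}{^{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
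\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Period maps and strong rigidity]{$p$-adic period maps and strong rigidity\\ of $p$-adically uniformized varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over $\Qb$, and let $\Gm$ be the topological fundamental group of its Berkovich space. We show that every $p$-adic representation of $\Gm$ whose flat bundle is rigid gives an equivariant map from the universal covering of $X$ to a period domain of Rapoport and Zink. We deduce a non-archimedean analog of Siu's strong rigidity theorem for irreducible quotients, of dimension at least two, of products of Drinfeld's spaces $\Omega^2$ or $\Omega^3$ over $\Qp$: a totally degenerate variety with the dimension and the homotopy type of such a quotient is birational to one. We also show that every Zariski dense representation of $\Gm$ in $\SL_2$ comes either from a curve or, by Cherednik's interchange of invariants, from a quaternion Shimura variety.
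\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a connected smooth projective variety over $\Qb$. Once $\Qb$ is identified with $\B{C}$, it has two topological fundamental groups: the group $\Dt$ of the complex manifold $X(\B{C})$ and the group $\Gm$ of the Berkovich space $X\an$. The most remarkable varieties with a large $\Gm$ are the compact quotients of products of Drinfeld upper half-spaces (see \cite{Mum1,Mus,Ku}). By the work of Cherednik \cite{Ch}, Drinfeld \cite{Dr}, Rapoport and Zink \cite{RZ} and Varshavsky \cite{V1,V2}, the congruence quotients are Shimura varieties. For them $\Dt$ and $\Gm$ are arithmetic subgroups of two algebraic groups which differ only at $p$ and at infinity.

In \cite{V2} Varshavsky asks how the two uniformizing spaces and the two groups are related in general, and he names the absence of a notion of a $p$-adic symmetric space as the main difficulty. All the results just quoted start from a space or a moduli problem given in advance. In this paper we go in the opposite direction. We start from an arbitrary $X$ and a representation of $\Gm$, and we construct the space and the map to it.

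Over $\B{C}$ such a theory is well known. Simpson \cite{Si} showed that a rigid representation of $\Dt$ gives an equivariant holomorphic map to a Griffiths period domain. Siu \cite{Siu} showed that ball quotients of dimension at least two are determined among K\"ahler manifolds, up to conjugation, by their homotopy type. Corlette and Simpson \cite{CS} showed that Zariski dense representations of $\Dt$ in $\SL_2$ come from curves or from Shimura varieties. We prove an analog of each of these theorems for $\Gm$.

A $p$-adic representation of $\Gm$ defines an algebraic flat bundle on $X$. If this bundle is rigid, Simpson's theorem equips it with a Hodge filtration. The First Main Theorem says that this filtration, although it is produced by complex analysis, is weakly admissible at every point of the $p$-adic universal covering. Thus one filtered bundle has two period maps, to a Griffiths domain and to a period domain of Rapoport and Zink inside the same flag variety. Moreover, the monodromy is non-compact on one side exactly when it is non-compact on the other. The Second Main Theorem is the strong rigidity. It applies, for example, to Mumford's fake projective plane \cite{Mum2}. Theorem \ref{T:two} shows that in rank two the interchange of invariants is forced by topology alone.

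The idea of working with a variety together with a flat bundle and a map to a flag variety is taken from \cite{V2}. The proof of the First Main Theorem has two parts. First, a theorem of Petrov \cite{Pe} and a counting argument, modelled on those of Esnault and Groechenig \cite{EG1,EG2}, show that our flat bundle also comes from an \'etale local system. We then have two $p$-adic local systems with the same connection: a topological one, in general without a lattice, and an \'etale one. Secondly, we show that on the Fargues--Fontaine curve one is a modification of the other, up to a constant line bundle. This is the main new step. It uses the finiteness theorem of Ansch\"utz, Le Bras and Mann \cite{ALM}.

The closest earlier work on period maps runs the other way: Shimizu \cite{Sh} and Howe and Klevdal \cite{HK} begin with a de Rham local system, or a variation of $p$-adic Hodge structure, and describe it locally or on a covering. The works \cite{PV} and \cite[\S6]{V2} classify uniformizations within a prescribed class of spaces.

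The results are stated in the second section and proved in the third and the fourth. The fifth section treats rank two, and the sixth records what is left open. The appendix contains an inequality for Euler characteristics.

\medskip
\centerline{\bf Notation and conventions}

1) A $p$-adic field is a finite extension of $\Qp$ inside $\Qb$. Its absolute Galois group is denoted by $G_K$. The completion of $\Qb$ is denoted by $C$.

2) We fix a field isomorphism $\Qb\cong\B{C}$.

3) For a variety $Y$ over $\Qb$ let $Y\an$ be the Berkovich space of $Y_C$. For a model $Y_K$ over a $p$-adic field let $Y_K\an$ be its Berkovich space over $K$.

4) A flat bundle is a vector bundle with an integrable connection. We write $\End^0$ for endomorphisms of trace zero.

5) A fibration is a surjective morphism with connected fibers onto a smooth projective curve.

6) A semistable model is a projective strictly semistable model over the ring of integers of some $p$-adic field. Its strata are the connected components of the intersections of components of the special fiber. After an unramified extension we assume that they are geometrically connected.

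\section{Statement of the results}

\begin{Emp} \label{E:setup}
Let $X$ be a connected smooth projective variety of positive dimension over $\Qb$. The space $X\an$ is compact and locally contractible \cite{Be2}. Hence it has a universal covering $\wt{X}$, and $\Gm:=\pi_1(X\an)$ is finitely generated. Set $\Dt:=\pi_1(X(\B{C}))$. Finite coverings of $X\an$ are algebraic, so we have a surjection of profinite completions $\pi_1^{et}(X)=\widehat{\Dt}\to\widehat{\Gm}$.

The space $X\an$ is the inverse limit of the compact spaces $X_K\an$. Therefore for a large $p$-adic field $K$ the covering $\wt{X}$ descends to a $\Gm$-covering $\wt{X}_K\to X_K\an$. We fix this descent and enlarge $K$ whenever necessary.

A finite-dimensional representation $V$ of $\Gm$ over $\Qb$ is defined over some $K$. It gives a flat bundle $\Gm\backslash(\wt{X}_K\times V)$ and thus, by GAGA, a flat bundle $E(V)$ on $X$. Horizontal functions on $\wt{X}$ are constant. Hence $H^0_{\dR}(X,E(V))=V^{\Gm}$, and flat subbundles of $E(V)$ correspond to subrepresentations of $V$.
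\end{Emp}

\begin{Emp} \label{E:rigid}
Let $E$ be a flat bundle, a complex local system or a lisse sheaf on $X$. For a smooth closed subvariety $Y\subset X$ let $h^i(Y,E)$ be the dimension of its de Rham, Betti or \'etale cohomology respectively. We say that $E$ \emph{comes from a curve} if $\End E$ is trivial on a smooth fiber $Z$ of some fibration of $X$, that is, if $h^0(Z,\End E)=(\rk E)^2$. We call $E$ \emph{rigid} if it is absolutely irreducible, its determinant is trivial, and one of the following holds:

i) $h^1(X,\End^0E)=0$;

ii) $\rk E=2$, $h^0(X,\Sym^mE)=0$ for all $m>0$, and $E$ does not come from a curve.

\noindent Condition i) is the usual cohomological rigidity. The vanishing in ii) means that the monodromy is Zariski dense in $\SL_2$.

A rigid complex local system is an isolated point of the character variety, and it is defined over a ring of algebraic integers. See \cite[Thm. 1.1]{EG1} for i) and \cite[Thm. 1]{CS} for ii). In particular, there are only finitely many of them in each rank. By \cite[\S4]{Si}, each of them underlies a polarized complex variation of Hodge structure, unique up to a shift.

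Thus every rigid flat bundle $E$ has an algebraic \emph{Hodge filtration} $F$. It satisfies Griffiths transversality, and it is trivial if and only if the complex monodromy of $E$ is unitary. We index it by a coset of $\B{Z}$ in $\B{Q}$ in such a way that $\sum_i i\rk\gr_F^iE=0$.
\end{Emp}

\begin{Emp} \label{E:dom}
Let $V$ be a finite-dimensional vector space over a $p$-adic field $Q$, and let $\rho:\Gm\to\SL(V)$ be a homomorphism. For each $\Qp$-embedding $\tau:Q\to\Qb$ set $V_\tau:=V\otimes_{Q,\tau}\Qb$ and $E_\tau:=E(V_\tau)$.

Suppose that all $E_\tau$ are rigid. Let $\C{F}$ be the variety of families $(F_\tau)$, where $F_\tau$ is a filtration of $V_\tau$ of the same type as the Hodge filtration of $E_\tau$. Since the $E_\tau$ are trivialized on $\wt{X}$, their Hodge filtrations define a $\rho$-equivariant analytic map $\pi:\wt{X}\to\C{F}\an$.

For a subspace $W$ of a filtered vector space set $\deg_FW:=\sum_i i\dim\gr_F^iW$. Let $\C{F}^{ss}\subset\C{F}\an$ be the set of points satisfying
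\begin{equation} \label{Eq:ss}
\sum_\tau\deg_{F_\tau}(W_\tau)\leq0\quad\text{for every $Q$-subspace }W\subset V.
\end{equation}
This open subset is the period domain of Rapoport and Zink for the group $\mathbf{R}_{Q/\Qp}\PGL(V)$ and the trivial isocrystal (see \cite[Ch. 1]{RZ} and \cite{DOR}). When $Q=\Qp$ and $\C{F}=\B{P}^{d-1}$, it is Drinfeld's space $\Omega^d$, the complement of all $\Qp$-rational hyperplanes.
\end{Emp}

\begin{Mainf}
Suppose that $E_\tau$ is rigid for one $\tau$. Then

a) $E_\tau$ is rigid for every $\tau$;

b) the period map $\pi$ takes $\wt{X}$ into $\C{F}^{ss}$;

c) the following are equivalent: $\pi$ is constant; the complex monodromy of every $E_\tau$ is unitary; $\rho(\Gm)$ is relatively compact in $\SL(V)$.
\end{Mainf}

\begin{Emp} \label{E:deg}
To verify rigidity in terms of $\Gm$ we will use the following condition:

\smallskip
$(*)$ $X$ has a semistable model such that every component of the special fiber has first Betti number zero.
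\smallskip

\noindent We call $X$ \emph{totally degenerate} if it has a semistable model such that $H^i(Z,\C{O}_Z)=0$ for all strata $Z$ and all $i>0$. This implies $(*)$.
\end{Emp}

\begin{Cor} \label{C:lattice}
Suppose that $X$ satisfies $(*)$ and that $\Gm$ is isomorphic to a lattice in $\mathbf{G}(Q)$, where $\mathbf{G}$ is an absolutely simple adjoint group of rank at least two over a $p$-adic field $Q$. Then $\wt{X}$ has a non-constant equivariant map to a period domain of filtrations of $V=\Lie\mathbf{G}$.
\end{Cor}

\begin{Emp} \label{E:quot}
Let $d\in\{2,3\}$ and $r\geq1$ be such that $n:=r(d-1)\geq2$. Let $\La\subset\PGL_d(\Qp)^r$ be a torsion-free irreducible lattice. It is cocompact, and its cohomological dimension is $n$ (see \cite{Se}). Let $\chi(\La)$ be its Euler characteristic. By \cite[Lem. 2.9]{V2}, there is a smooth projective variety $X_\La$ with $X_\La\an=\La\backslash(\Omega^d)^r$. The space $(\Omega^d)^r$ retracts onto a product of buildings \cite{Be2}, so $X_\La\an$ is a $K(\La,1)$.

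By a \emph{twist} of $\La$ we mean its image under an automorphism of $\PGL_d(\Qp)^r$ which on each factor is either the identity or the inverse transpose. Twists play the role of complex conjugation in Siu's theorem.
\end{Emp}

\begin{Mains}
Suppose that we are given an isomorphism $\Gm\cong\La$. If $d=3$, assume also that $X$ satisfies $(*)$.

a) The isomorphism is induced by a morphism $f:X\to X_{\La'}$ for some twist $\La'$ of $\La$.

b) Suppose that $\dim X=n$ and that $X\an$ is homotopy equivalent to $X_\La\an$. Then $f$ is surjective and $(-1)^n\chi(X,\C{O}_X)\geq(-1)^n\chi(\La)$. Equality holds if and only if $f$ is birational.

c) If in the situation of b) the variety $X$ is totally degenerate, then $f$ is birational. If moreover the canonical bundle of $X$ is nef, then $f$ is an isomorphism.
\end{Mains}

The classification of representations of rank two is stated in Section 5.

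\section{Proof of the First Main Theorem}

{\bf Step 1}. By a lisse $Q$-sheaf on $X_K$ we mean a continuous representation of $\pi_1^{et}(X_K)$ over $Q$. Assume that $K$ contains all conjugates of $Q$. A de Rham lisse $Q$-sheaf $\B{L}$ has an associated filtered flat bundle $D(\B{L})=\bigoplus_\tau D_\tau(\B{L})$, satisfying Griffiths transversality, and there is an isomorphism
\begin{equation} \label{Eq:comp}
\B{L}\otimes_{Q,\tau}\C{O}\B{B}_{\dR}\cong D_\tau(\B{L})\otimes_{\C{O}}\C{O}\B{B}_{\dR}
\end{equation}
compatible with filtrations and connections. Each $D_\tau$ commutes with tensor operations and pull-backs (see \cite[\S\S7--8]{Sc} and \cite[Thm. 3.9]{LZ}). Scholze's comparison theorem \cite[Thm. 8.4]{Sc} implies that for every smooth closed $Y\subset X$ we have
\begin{equation} \label{Eq:h}
h^i(Y,\B{L})=h^i(Y,D_\tau(\B{L})).
\end{equation}

\begin{Lem} \label{L:stable}
Let $\B{L}$ be a de Rham lisse $Q$-sheaf on $X_K$ whose restriction to $X$ is absolutely irreducible. Then each $D_\tau(\B{L})$ is irreducible on $X$. It is rigid if and only if $\B{L}|_X$ is rigid, and in this case its filtration is a shift of its Hodge filtration.
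\end{Lem}

\begin{proof}
Set $D:=D_\tau(\B{L})$. Let $Y\subset X$ be a smooth complete intersection curve. By the Lefschetz theorem, $\B{L}|_Y$ is absolutely irreducible. We first show that the graded Higgs bundle $\gr D|_Y$, which has degree zero, is stable. The argument follows the ideas of Deninger and Werner \cite{DW}.

Suppose that $\C{G}\subset\gr D|_Y$ is a graded Higgs subbundle of degree $\geq0$ and of rank $k$, where $0<k<\rk D$. Then $M:=\det\C{G}$ lies in a single piece $\gr^j\bigwedge^kD|_Y$ and is killed by the Higgs field. The kernel of the Higgs field on $\gr^j\C{O}\B{B}_{\dR}$ is $\widehat{\C{O}}(j)$ (see \cite[Cor. 6.13]{Sc}). Hence the graded form of (\ref{Eq:comp}) gives an embedding
$$M\otimes\widehat{\C{O}}\hookrightarrow\textstyle\bigwedge^k\B{L}\otimes_{Q,\tau}\widehat{\C{O}}(j).$$
Choose an invertible subsheaf $M_0\subset M$ of degree zero, and let $Y_\infty$ be the inverse limit of the pointed connected finite \'etale coverings of $Y_C$. Then $\widehat{\C{O}}(Y_\infty)=C$ (see \cite[\S4]{He1}). The class of $M_0$ lies in the profinite group $\mathrm{Pic}^0(Y_K)$, so $M_0\otimes\widehat{\C{O}}$ is trivial on $Y_\infty$ (see \cite[\S3]{He2}). Taking sections over $Y_\infty$, we get a $\pi_1^{et}(Y)$-stable line in $\bigwedge^k(\B{L}_y\otimes_{Q,\tau}C)$, where $y$ is the base point. This line satisfies the Pl\"ucker relations, because $M$ does. It therefore defines an invariant subspace of dimension $k$, a contradiction.

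A flat subbundle of $D|_Y$ has degree zero, and its associated graded is a Higgs subsheaf of $\gr D|_Y$. So $D$ is irreducible. The remaining conditions in \ref{E:rigid} involve only the numbers $h^i$ of tensor constructions on smooth subvarieties. By (\ref{Eq:h}), they hold for $D$ if and only if they hold for $\B{L}|_X$.

Suppose that they hold. Let $F$ be the given filtration of $D$, and let $F'$ be the Hodge filtration, shifted so as to be indexed by $\B{Z}$. Since $D|_Y$ is an irreducible variation of Hodge structure, $\gr_{F'}D|_Y$ is stable as well \cite{Si}. Let $s$ be the largest integer such that $F^i\subset F'^{i+s}$ on $Y$ for all $i$. The identity induces a non-zero morphism $\gr_FD|_Y\to\gr_{F'}D|_Y$ of degree $s$, which by stability is an isomorphism. Hence $F^i=F'^{i+s}$ on $Y$. The number $s$ is determined by the ranks, and the curves $Y$ cover $X$. This proves the lemma.
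\end{proof}

{\bf Step 2}. We will use the following theorem of Petrov \cite[Thm. 1]{Pe}: a lisse $\Qb$-sheaf on $X_K$ whose restriction to $X$ is irreducible becomes de Rham after a twist by a character of $G_K$.

\begin{Lem} \label{L:count}
Every rigid flat bundle on $X$ is isomorphic to $D_{\id}(\B{L})$ for some $Q$, some $K$ and some de Rham lisse $Q$-sheaf $\B{L}$ on $X_K$ such that $\B{L}|_X$ is rigid.
\end{Lem}

\begin{proof}
Fix a rank $m$, and let $\C{R}$ be the finite set of isomorphism classes of rigid complex local systems of rank $m$. By the Riemann--Hilbert correspondence, there are exactly $|\C{R}|$ rigid flat bundles of rank $m$.

View the elements of $\C{R}$ as representations of $\Dt$ over $\Qb$. They are integral, so they extend continuously to $\widehat{\Dt}$. Thus $\C{R}$ is also the set of rigid lisse $\Qb$-sheaves of rank $m$ on $X$. The group $G_K$ permutes this set. Enlarging $K$, we may assume that it fixes each element and that $\pi_1^{et}(X_K)=\widehat{\Dt}\rtimes G_K$. For $\sigma\in\C{R}$, defined over $Q$, Schur's lemma then gives a continuous homomorphism $G_K\to\PGL_m(Q)$. It lifts to $\SL_m(Q)$ on an open subgroup. So $\sigma$ extends to $X_K$ for a larger $K$ (compare \cite[Thm. 4]{Si}), and by Petrov's theorem it has a de Rham extension $\B{L}_\sigma$.

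By Lemma \ref{L:stable}, the flat bundle $D_{\id}(\B{L}_\sigma)$ is rigid. If $D_{\id}(\B{L}_\sigma)\cong D_{\id}(\B{L}_{\sigma'})$, then (\ref{Eq:h}) gives $h^0(X,\sigma^\vee\otimes\sigma')\neq0$, so that $\sigma=\sigma'$. An injection between finite sets of the same cardinality is surjective.
\end{proof}

{\bf Step 3}. Now we prove a). We may assume that $E_{\id}$ is rigid. Choose $\B{L}$ as in Lemma \ref{L:count} with $D_{\id}(\B{L})\cong E_{\id}$. The theorem for $V\otimes_QQ'$ implies the theorem for $V$, so we may assume that $V$ and $\B{L}$ have the same coefficient field $Q$.

Let $\C{C}$ be the Fargues--Fontaine curve of $C$, and let $\infty$ be its distinguished point. We need the following facts from \cite{FF}. The curve $\C{C}$ is a Dedekind scheme with $H^0(\C{C},\C{O})=\Qp$. The point $\infty$ has degree one, and its completed local ring is $B_{\dR}^+$, with the usual uniformizer $t$. Subbundles of a trivial bundle have degree $\leq0$. Finally, $\infty$ is the only closed point with a finite $G_K$-orbit \cite[Prop. 10.1.1]{FF}. In particular, a $G_K$-equivariant torsion coherent sheaf is supported at $\infty$.

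We also need the following finiteness theorem (\cite[Thm. 1.2.6]{ALM}; see also \cite{LNRZ}). Let $\B{W}$ be a pro-\'etale $\Qp$-local system on the analytic space of $X_C$, not necessarily having a lattice. Then the derived direct image of $\B{W}\otimes\C{O}$ from the relative Fargues--Fontaine curve of $X_C$ to $\C{C}$ is a perfect complex. Its global sections are $R\Gm(X_C,\B{W})$, and its reduction modulo the $m$-th power of the ideal of $\infty$ is $R\Gm(X_C,\B{W}\otimes\B{B}^+_{\dR}/t^m)$. Hence its zeroth cohomology sheaf $\C{N}$ is coherent and satisfies
\begin{equation} \label{Eq:N}
H^0(\C{C},\C{N})=H^0(X_C,\B{W}),\qquad\widehat{\C{N}}_\infty=H^0(X_C,\B{W}\otimes\B{B}_{\dR}^+).
\end{equation}
The construction is functorial in the pair $(X_C,\B{W})$.

Let $\B{V}$ be the $Q$-local system on $X_K\an$ defined by $\wt{X}_K$ and $\rho$. It is locally constant in the analytic topology. Hence it is de Rham, and $D_\tau(\B{V})$ is $E_\tau$ with the trivial filtration. We apply the above to $\B{W}:=\C{H}om_Q(\B{V},\B{L})$. The sheaf $\C{N}$ is then $G_K$-equivariant and has an action of $Q$. Its torsion is supported at $\infty$ and vanishes by (\ref{Eq:N}), so $\C{N}$ is a vector bundle.

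Let $N_\tau$ be the $K$-vector space of horizontal maps $E_\tau\to D_\tau(\B{L})$ on $X_K$, and set $N:=\bigoplus_\tau N_\tau$. Elements of $N$ are horizontal sections of $\B{W}\otimes\C{O}\B{B}_{\dR}$, that is, sections of $\B{W}\otimes\B{B}_{\dR}$. By \cite[Thm. 7.11]{Sc}, the comparison of $\B{B}_{\dR}$-cohomology with de Rham cohomology holds for every $\B{B}^+_{\dR}$-local system associated with a filtered flat bundle. In degree zero it gives
\begin{equation} \label{Eq:NdR}
\widehat{\C{N}}_\infty[1/t]=N\otimes_KB_{\dR}.
\end{equation}

Let $a$ generate $Q$ over $\Qp$. By (\ref{Eq:NdR}), the characteristic polynomial of $a$ on $\C{N}$ is $\prod_\tau(T-\tau(a))^{\dim N_\tau}$. Its coefficients lie in $H^0(\C{C},\C{O})=\Qp$, so $\dim N_\tau$ does not depend on $\tau$. As $\dim N_{\id}=1$, each $N_\tau$ is spanned by one non-zero map $\nu_\tau$. By Lemma \ref{L:stable}, its target is rigid, and in particular irreducible. The ranks are equal, so
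\begin{equation} \label{Eq:nu}
\nu_\tau:E_\tau\overset{\sim}{\to}D_\tau(\B{L}).
\end{equation}
This proves a). By the same lemma, $\nu_\tau$ takes $F^iE_\tau$ onto $\Fil^{i+c_\tau}D_\tau(\B{L})$ for some constant $c_\tau\in\B{Q}$.

\medskip
{\bf Step 4}. Next we prove b). Fix a $Q$-subspace $W\subset V$. The points at which it violates (\ref{Eq:ss}) form a Zariski closed subset of $\C{F}$, defined over $K$. Its preimage in $\wt{X}_K$ is a closed analytic subset. If it is non-empty, it has a point over a finite extension of $K$. Thus it suffices to check the inequality at a point $x\in\wt{X}_K(K)$ for every large $K$.

The stalk of $\B{V}$ at $x$ is $V$ with the trivial Galois action. Hence restriction to $x$ defines a $G_K$-equivariant map of vector bundles on $\C{C}$,
$$e_x:\C{N}\otimes_QV\to\B{L}_x\otimes_{\Qp}\C{O}_{\C{C}}.$$
By (\ref{Eq:NdR}), over $B_{\dR}$ it becomes the map
$$(N\otimes_QV)\otimes_KB_{\dR}\to D(\B{L})_x\otimes_KB_{\dR}=\B{L}_x\otimes_{\Qp}B_{\dR},$$
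which is an isomorphism by (\ref{Eq:nu}). So $e_x$ is injective with a torsion cokernel. The cokernel is equivariant, hence $e_x$ is an isomorphism outside $\infty$.

Let $\C{S}_W\subset\B{L}_x\otimes\C{O}_{\C{C}}$ be the saturation of $e_x(\C{N}\otimes_QW)$. We compute its degree as in the proof in \cite{FF} that admissible filtered modules are weakly admissible. Let $\C{N}_0$ be the vector bundle which agrees with $\C{N}$ outside $\infty$ and whose completed stalk at $\infty$ is $N\otimes_KB^+_{\dR}$. Equip $D_W:=N\otimes_QW\subset D(\B{L})_x$ with the induced filtration. The bundles $\C{N}_0\otimes_QW$ and $\C{S}_W$ agree outside $\infty$. Since $\B{L}_x\otimes B^+_{\dR}=\Fil^0(D(\B{L})_x\otimes B_{\dR})$, their completed stalks at $\infty$ are, respectively,
$$D_W\otimes B^+_{\dR}\qquad\text{and}\qquad\sum_i\Fil^iD_W\otimes t^{-i}B^+_{\dR}.$$
Therefore
$$\deg\C{S}_W=\dim_QW\cdot\Big(\deg\C{N}_0+\sum_\tau c_\tau\Big)+\sum_\tau\deg_{F_\tau(x)}(W_\tau).$$
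For $W=V$ both the left hand side and the last sum are zero, so the expression in brackets vanishes. For an arbitrary $W$ the last sum is thus the degree of a subbundle of a trivial bundle, hence it is $\leq0$. This proves b).

\medskip
{\bf Step 5}. It remains to prove c). Each $V_\tau$ is irreducible, so $\pi$ is constant if and only if all the Hodge filtrations are trivial. By \ref{E:rigid}, this means that every $E_\tau$ has unitary monodromy.

Suppose that $\rho(\Gm)$ is relatively compact. Then $\rho$ extends to $\widehat{\Gm}$, so $\B{V}$ is a lisse sheaf. Lemma \ref{L:stable}, applied to $\B{V}$, shows that the Hodge filtrations are trivial.

Conversely, suppose that they are trivial. Then $D_\tau(\B{L})$ has its only jump in degree $c_\tau$. Hence $t^{-c_\tau}\nu_\tau$ is a horizontal section of $\B{W}\otimes\Fil^0\C{O}\B{B}_{\dR}$, so it lies in $\widehat{\C{N}}_\infty$. It follows that $e_x$ is surjective at $\infty$, and so is an isomorphism. Taking global sections and using (\ref{Eq:N}), we get $H^0(X_C,\B{W})\otimes_QV\cong\B{L}_x$. Thus some morphism $\B{V}\to\B{L}$ over $C$ is an isomorphism at $x$, and hence everywhere. A lattice in $\B{L}$ now defines a locally constant equivariant map from $\wt{X}$ to the set of lattices in $V$. As $\wt{X}$ is connected, $\Gm$ fixes a lattice. This completes the proof. \qed

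\section{Proof of the Second Main Theorem}

We begin with two criteria, corresponding to conditions ii) and i) of \ref{E:rigid}.

\begin{Lem} \label{L:curve}
Let $\rho:\Gm\to\GL(V)$ be a representation over $\Qb$ with a torsion-free image. Suppose that $E(V)$ is trivial on a smooth fiber of a fibration $g:X\to Y$. Then $\rho$ factors through the homomorphism from $\Gm$ to the free group $\pi_1(Y\an)$.
\end{Lem}

\begin{proof}
The group $\pi_1(Y\an)$ is free, because $Y\an$ retracts onto a graph \cite[Ch. 4]{Be1}. Let $P\to X\an$ be the $\rho(\Gm)$-torsor defined by $\rho$. The map $g\an$ is a surjection of compact Hausdorff spaces with connected fibers. Hence $P$ descends over any open subset of $Y\an$ above which it is trivial on every fiber. We have to show that it is trivial on all fibers.

Let $Y^\circ\subset Y$ be the locus over which $g$ is smooth. The complex monodromy of $E(V)$ is trivial on all smooth fibers. Since relative de Rham cohomology commutes with base change, $E(V)$ is trivial on every geometric fiber over $Y^\circ$. Take $y\in(Y^\circ)\an$, and let $\overline{X}_y$ be the base change of the fiber $X_y\an$ to a completed algebraic closure of its field of definition. The horizontal sections of $E(V)$ on $\overline{X}_y$ form the local system defined by $V$, so $P$ has a section over $\overline{X}_y$. The space $\overline{X}_y$ is compact and connected, and its projection to $X_y\an$ is a quotient by a Galois group, hence is open. So the image of the section is a compact connected component of $P|_{X_y\an}$. Its stabilizer is finite, hence trivial. Thus $P$ is trivial on $X_y\an$.

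Now let $y\in Y\smallsetminus Y^\circ$, and let $U$ be a small open disc around $y$. By the above, $P$ descends to $U\smallsetminus\{y\}$. This space is simply connected, so $P$ is trivial over $g^{-1}(U\smallsetminus\{y\})$. By the Riemann extension theorem, a connected smooth analytic space stays connected after the removal of a divisor \cite[\S3.3]{Be1}. Therefore $P$ is trivial over $g^{-1}(U)$.
\end{proof}

\begin{Prop} \label{P:van}
Suppose that $X$ satisfies $(*)$. Let $W$ be a finite-dimensional representation of $\Gm$ over $\B{Q}$ which preserves a positive definite form and satisfies $H^1(\Gm,W)=0$. Then $H^1_{\dR}(X,E(W\otimes\Qb))=0$.
\end{Prop}

\begin{proof}
Let the model in $(*)$ be defined over the integers of $K$, and let $\Sigma$ be its dual complex. By \cite[\S5]{Be2}, both $X_K\an$ and $X\an$ retract onto $\Sigma$. Hence $\Gm=\pi_1(\Sigma)$, and we may take for $\wt{X}_K$ the generic fiber of the covering of the formal model defined by the universal covering $\wt{\Sigma}$. Write $Z_v$ and $Z_e$ for the strata corresponding to a vertex $v$ and an edge $e$ of $\wt{\Sigma}$. By the Cartan--Leray spectral sequence and the assumption on $H^1(\Gm,W)$, it suffices to show that $(H^1_{\dR}(\wt{X}_K)\otimes W)^\Gm=0$.

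We use the Hyodo--Kato isomorphism and the weight spectral sequence of \cite{Mo}; see \cite{GK} for spaces which are not quasi-compact. In total degree one there are three terms. The first is $E_2^{1,0}=H^1(\wt{\Sigma},K)=0$. The second is $E_1^{0,1}=\prod_vH^1(Z_v)$, which vanishes by $(*)$. The third is $E_1^{-1,2}=C^1(\wt{\Sigma},K)$, and $d_1$ on it consists of the coboundary and the Gysin maps to the groups $H^2(Z_v)$. Thus $H^1_{\dR}(\wt{X}_K)$ embeds equivariantly into the space of $1$-cocycles $c$ such that $\sum_ec(e)[Z_e]=0$ in $H^2(Z_v)$ for each $v$, where $e$ runs over the edges starting at $v$.

Let $m_e>0$ be the degree of $Z_e$ with respect to an ample line bundle on the model. An element of $(H^1_{\dR}(\wt{X}_K)\otimes W)^\Gm$ is then a $1$-cocycle $c$ on $\Sigma$ with values in the local system $W\otimes K$ such that
$$\sum_{e\text{ starts at }v}m_ec(e)=0\quad\text{for each }v.$$
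These are finitely many linear equations over $\B{Q}$, so it suffices to show that every rational solution is zero. As $H^1(\Sigma,W)=H^1(\Gm,W)=0$, we have $c=\delta b$. Summation by parts gives $\sum_em_e\langle c(e),c(e)\rangle=\sum_em_e\langle c(e),\delta b(e)\rangle=0$. Hence $c=0$.
\end{proof}

\begin{Emp} \label{E:Marg}
Let $\La$ be a lattice as in Corollary \ref{C:lattice} or in \ref{E:quot}. By Margulis' arithmeticity theorem \cite[Ch. IX]{Ma}, it is an $S$-arithmetic subgroup of $\mathbf{I}(F)$, where $F$ is a totally real field and $\mathbf{I}$ is an absolutely simple adjoint group over $F$, compact at all archimedean places. The factors of the ambient group are completions of $\mathbf{I}(F)$. In particular, the projection of $\La$ to each factor is injective, Zariski dense and unbounded.

The $\B{Q}$-vector spaces $\Lie\mathbf{I}$ and $\End_F(\Lie\mathbf{I})$ carry invariant positive definite forms. If every factor has rank at least two, then all subgroups of finite index in $\La$ have Kazhdan's property (T) \cite[Ch. III]{Ma}. Their first cohomology with coefficients in these two spaces is then zero.
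\end{Emp}

\begin{proof}[Proof of Corollary \ref{C:lattice}]
The representation $\End^0(V_{\id})$ is a direct summand of $\End_F(\Lie\mathbf{I})\otimes_{\B{Q}}\Qb$. By \ref{E:Marg} and Proposition \ref{P:van}, the bundle $E_{\id}$ is rigid. As the lattice is unbounded, the First Main Theorem gives the assertion.
\end{proof}

\begin{Emp}
We prove part a) of the Second Main Theorem. Identify $\Gm$ with $\La$. The preimage of $\La$ in $\SL_d(\Qp)^r$ is a finitely generated linear group, so it has a torsion-free characteristic subgroup of finite index. This subgroup maps isomorphically onto a normal subgroup $\Gm'\subset\Gm$ of finite index. Let $X'\to X$ be the corresponding finite \'etale covering. If $X$ satisfies $(*)$, then so does $X'$, since the covering comes from the dual complex. Let $V_i=\Qp^d$ be the representation of $\Gm'$ given by the $i$-th factor, and let $E_i$ be its flat bundle on $X'$.

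We claim that $E_i$ is rigid. For $d=3$ this follows from \ref{E:Marg} and Proposition \ref{P:van} with $W=\Lie\mathbf{I}$. Let $d=2$. By Zariski density, we only have to show that $E_i$ does not come from a curve. If it did, then Lemma \ref{L:curve}, applied to the faithful representation $\End V_i$, would embed $\Gm'$ into a free group. This is impossible, since $\Gm'$ has cohomological dimension $n\geq2$.

The image of $\Gm'$ in $\SL(V_i)$ is unbounded. By the First Main Theorem, the Hodge filtration of $E_i$ is non-trivial. For $d=3$ it cannot be a full flag. Indeed, Langer and Simpson \cite[Thm. 1.6]{LS} proved that a variation of Hodge structure of type $(1,1,1)$ with monodromy Zariski dense in $\SL_3$ projectively factors through an orbicurve. Such a variation comes from a curve, and Lemma \ref{L:curve} excludes this as before.

So the filtration consists of one line or one hyperplane. By (\ref{Eq:ss}), at each point of $\wt{X}$ this line lies in no rational hyperplane, or this hyperplane contains no rational line. Hence the period map $\pi_i$ takes values in Drinfeld's space of $V_i$ or of its dual.

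For $\gamma\in\Gm$ choose a lift $g\in\GL_d(\Qp)$ of its $i$-th component. The map $(x,v)\mapsto(\gamma x,gv)$ normalizes the action of $\Gm'$ on $\wt{X}\times V_i$. It thus defines an isomorphism $\gamma^*E_i\cong E_i$, which preserves the Hodge filtration by uniqueness. So $\pi_i$ is equivariant for the whole group $\Gm$. The product of the $\pi_i$ descends to a map $X_K\an\to(X_{\La'})_K\an$ for a suitable twist $\La'$. By GAGA, this is the required morphism $f$.
\end{Emp}

\begin{Emp}
Assume the hypotheses of b). Choose a $\La$-module $A$ with $H^n(\La,A)\neq0$. Since $\wt{X}$ is contractible, the composition
$$H^n(\La,A)\to H^n(f(X)\an,A)\to H^n(X\an,A)$$
is an isomorphism. The topological dimension of $f(X)\an$ is at most $\dim f(X)$ (see \cite[\S3.2]{Be1}). Hence $f$ is surjective.

By \cite[Cor. 3.14]{V2}, the manifold $X_{\La'}(\B{C})$ is a quotient of a product of balls. By the proportionality principle \cite[Prop. A.1]{V2} and the Riemann--Roch theorem, $\chi(X_{\La'},\C{O})=\chi(\La)$. Now b) follows from Proposition \ref{P:chi} and Serre duality.

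If $X$ is totally degenerate, then the resolution of the structure sheaf of the special fiber by the structure sheaves of the strata gives $\chi(X,\C{O}_X)=\chi(\Sigma)$. Since $\Sigma$ is a $K(\La,1)$, this equals $\chi(\La)$, so $f$ is birational. The ramification divisor of $f$ is effective and exceptional. If the canonical bundle of $X$ is nef, then this divisor is relatively nef, hence zero by the negativity lemma. So $f$ is \'etale and birational, that is, an isomorphism. \qed
\end{Emp}

\section{The case of rank two}

In rank two we can also describe the arithmetic relation between the two monodromy groups. No assumption on $X$ is needed. The conclusion should be compared with the uniformization of quaternion Shimura varieties in \cite[\S5]{V2}.

\begin{Thm} \label{T:two}
Let $\rho:\Gm\to\SL_2(\B{C})$ have Zariski dense image, and let $\bar{\rho}$ be its projection to $\PGL_2(\B{C})$. Suppose that $\bar{\rho}$ is non-trivial on $\pi_1(Z\an)$ for every smooth fiber $Z$ of every fibration of $X$. Then there exist a totally real field $F$, quaternion algebras $D$ and $D^{int}$ over $F$, a smooth projective alteration $X'\to X$, and a morphism $h$ from $X'$ to a connected Shimura variety of $D^{int}$ such that

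a) $D$ is totally definite, and $D_\lambda\cong D^{int}_\lambda$ for all finite places $\lambda\nmid p$ of $F$;

b) the image of $\Gm':=\pi_1((X')\an)$ has finite index in $\Gm$, and the pull-back of $\bar{\rho}$ to $\Gm'$ is induced by a homomorphism $\rho_D:\Gm'\to D^\times/F^\times$ and an isomorphism $D\otimes_F\B{C}\cong\mathrm{Mat}_2(\B{C})$;

c) for each finite $\lambda\nmid p$ the image of $\rho_D$ in $D_\lambda^\times/F_\lambda^\times$ is relatively compact, and the resulting representation of $\pi_1^{et}(X')$ is the projective $\lambda$-adic monodromy of $h$.
\end{Thm}

\begin{proof}
The matrix entries of $\rho$ generate a finitely generated ring. Hence there are a prime $\ell\neq p$ and an isomorphism $\B{C}\cong\Ql$ taking this ring into the integers of a finite extension of $\B{Q}_\ell$. Then $\rho$ extends to $\widehat{\Gm}$ and defines a lisse $\Ql$-sheaf $\B{V}$ on $X_K$. The Galois action on its stalk at every closed point is trivial.

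The corresponding representation of $\Dt$ is Zariski dense, and by our assumption it does not come from a curve. By Corlette and Simpson \cite[Thm. 2]{CS}, it is therefore a pull-back of a tautological representation of a polydisk Shimura stack. This gives a CM field $L$ with maximal real subfield $F$ and a polarized abelian scheme $A\to X$ with an action of $\C{O}_L$, having the following properties. The Rosati involution $\dagger$ induces complex conjugation on $L$. The first rational homology $H$ of a fiber has dimension two over $L$, and $\Dt$ acts on it with determinant one. Finally, $\B{V}|_X\cong V_{\lambda_0}A\otimes\Ql$ for some place $\lambda_0\mid\ell$ of $L$.

The set $D^{int}:=\{b\in\End_LH\,|\,b+b^\dagger=\tr b\}$ is a quaternion algebra over $F$. Its group of elements of norm one is the special unitary group of $H$. After adding a level structure, the period map of $A$ will be the morphism $h$.

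We may assume that $A$ is defined over $K$. By Schur's lemma, $\B{V}$ and $V_{\lambda_0}A\otimes\Ql$ differ on $X_K$ by a character of $G_K$. Hence
\begin{equation} \label{Eq:end}
\End_L(V_{\lambda_0}A)\otimes\Ql\cong\End\B{V}\quad\text{on }X_K.
\end{equation}
In particular, for each closed point $x$ the Galois group acts on $V_{\lambda_0}A_x$ by scalars. The rational character group of the toric part of the semistable reduction of $A_x$ is a vector space over $L$. If it were non-zero, inertia would act on $V_{\lambda_0}A_x$ with a non-trivial unipotent element. So every $A_x$ has potentially good reduction.

Pass to a finite \'etale covering on which $A$ has a level structure of level $\geq3$ prime to $p$. Consider the closure of the graph of the classifying map in the product of a projective model of this covering and the moduli scheme of polarized abelian varieties. Every $\Qb$-point of this closure extends to an integral point, so the closure is projective. By de Jong's theorem \cite[Thm. 6.5]{dJ}, after enlarging $K$ it is dominated by a semistable model $\C{X}'$ of an alteration $X'$ of $X$. Then $A$ extends to a polarized abelian scheme $\C{A}$ over $\C{X}'$, and the action of $\C{O}_L$ extends by normality. Each connected component of $(X')\an\times_{X\an}\wt{X}$ maps onto $\wt{X}$, so their number is at most the degree of the alteration. Hence the image of $\Gm'$ has finite index in $\Gm$.

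Let $\Sigma$ be the dual complex of $\C{X}'$, so that $\Gm'=\pi_1(\Sigma)$. Finite coverings of $\Sigma$ give finite \'etale coverings of $\C{X}'$ which split over every stratum. Therefore $\End\B{V}$ extends to a lisse sheaf on $\C{X}'$ which is constant on every stratum. As $\C{X}'$ is normal, (\ref{Eq:end}) shows that this extension is $\End_L(V_{\lambda_0}\C{A})\otimes\Ql$.

For a stratum $Z$ set $\C{B}_Z:=\End_{\C{O}_L}(\C{A}|_Z)[1/p]$. Over a finitely generated field of characteristic $p$, the endomorphisms of an abelian variety span the Galois invariant endomorphisms of its $\ell$-adic Tate module (Tate, Zarhin, Mori; see \cite[Ch. XII]{MB}). We apply this to the function field of the smooth variety $Z$ and take the component at $\lambda_0$. It follows that $\C{B}_Z$ has rank four over $\C{O}_L[1/p]$. Hence for every finite place $\lambda\nmid p$ of $F$ the natural injection
\begin{equation} \label{Eq:tate}
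\C{B}_Z\otimes_{\C{O}_F}F_\lambda\to\End_L(V_\lambda\C{A}|_Z)
\end{equation}
is an isomorphism of sheaves.

For strata $Z'\subset Z$ the restriction $\C{B}_Z\to\C{B}_{Z'}$ is injective. Its cokernel is torsion-free, because for $m$ prime to $p$ an endomorphism which kills $\C{A}[m]$ at one point of $Z$ kills it everywhere. The ranks are equal, so the restriction is bijective. Thus the $\C{B}_Z$ form a local system on $\Sigma$. In other words, $\Gm'$ acts on an $\C{O}_L[1/p]$-order $\C{B}$ in a quaternion algebra over $L$, preserving the Rosati involution.

Set $D:=\{b\in\C{B}\otimes\B{Q}\,|\,b+b^\dagger=\tr b\}$, where $\tr$ is the reduced trace. It is a quaternion algebra over $F$ on which $\dagger$ is the main involution. As $\dagger$ is positive, $D$ is totally definite. The action of $\Gm'$ defines $\rho_D:\Gm'\to\mathrm{Aut}_F(D)=D^\times/F^\times$, and its image is relatively compact at all finite $\lambda\nmid p$, since it preserves $\C{B}$.

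The isomorphisms (\ref{Eq:tate}) respect $\dagger$ and glue over the special fiber. They extend to $\C{X}'$ by properness, and their restrictions to $X'$ give a) and c). Finally, (\ref{Eq:end}) shows that $\C{B}\otimes_{\C{O}_L}\Ql$ and $\End\rho$ are isomorphic as algebras with an action of $\pi_1^{et}(X')$. This group surjects onto the profinite completion of $\Gm'$, which proves b).
\end{proof}

\section{On the scope of the results}

\begin{Emp}
The stability proved in Lemma \ref{L:stable} does not by itself imply (\ref{Eq:ss}). Let $X$ be a Mumford curve of genus at least two whose Schottky group lies in $\SL_2(\Qp)$ and is not cocompact there. The tautological line in the standard flat bundle has a stable associated graded. But $\wt{X}$ is the complement of the limit set in $\B{P}^1$, so it contains rational points.
\end{Emp}

\begin{Emp}
The First Main Theorem and Corollary \ref{C:lattice} hold in every rank and over every $p$-adic field. The restrictions in \ref{E:quot} were used only to determine the type of the Hodge filtration. For $d\geq4$, or over a larger field, our argument gives a map to some period domain, and we do not claim that it is Drinfeld's. We also do not know whether $(*)$ can be dropped for $d=3$, or whether the interchange of invariants of Theorem \ref{T:two} holds for rigid representations of arbitrary rank.
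\end{Emp}

\appendix
\section{The Euler characteristic of a ramified covering}

The following is an application of the standard $L^2$ methods explained in \cite{Ko}.

\begin{Prop} \label{P:chi}
Let $M\subset\B{C}^n$ be a product of balls, and let $Y=\Pi\backslash M$ be a compact quotient by a group acting freely. Let $f:X\to Y$ be a surjective morphism from a connected smooth projective variety of dimension $n$. Then $\chi(X,\omega_X)\geq\chi(Y,\omega_Y)$, with equality if and only if $\deg f=1$.
\end{Prop}

\begin{proof}
Set $\widehat{X}:=X\times_YM$, and let $z:\widehat{X}\to M$ be the projection, which is proper. A K\"ahler metric on $X$ lifts to a complete metric on $\widehat{X}$. The function $\psi:=|z|^2$ is bounded and plurisubharmonic, and it is strictly plurisubharmonic on a dense open set. By the Bochner--Kodaira inequality with the weight $e^{-\psi}$, a square integrable harmonic $(n,q)$-form with $q>0$ vanishes on this set, hence everywhere. A bounded weight does not change the reduced $L^2$-cohomology. So Atiyah's index theorem \cite{At} shows that $\chi(X,\omega_X)$ is the $\Pi$-dimension of the Hilbert space $\C{H}(\widehat{X})$ of square integrable holomorphic $n$-forms. Likewise $\chi(Y,\omega_Y)=\dim_\Pi\C{H}(M)$.

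Pull-back identifies $\C{H}(M)$ with a closed invariant subspace of $\C{H}(\widehat{X})$. This gives the inequality. If $\deg f=1$, equality holds by birational invariance.

Suppose that $\deg f>1$. Choose $z_0\in M$ outside the branch locus and two of its preimages $x_1\neq x_2$. Let $\eta$ be a smooth $(n,0)$-form with small support around $x_1$ which is holomorphic and non-zero near $x_1$. Consider the plurisubharmonic weight $\varphi:=\psi+2n\log|z-z_0|$. It is smooth and strictly plurisubharmonic on the support of $\bar{\partial}\eta$. By the $L^2$-estimate of H\"ormander and Demailly \cite[\S\S4--5]{De}, there is an $(n,0)$-form $u$ with $\bar{\partial}u=\bar{\partial}\eta$ and $\int|u|^2e^{-\varphi}<\infty$. Then $u$ vanishes at $x_1$ and $x_2$, and it is square integrable, because $\varphi$ is bounded above. The form $\eta-u\in\C{H}(\widehat{X})$ vanishes at $x_2$ but not at $x_1$, so it is not a pull-back. A non-zero closed invariant subspace has positive $\Pi$-dimension, hence the inequality is strict.
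\end{proof}

\end{document}
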